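\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=2.6truecm]{geometry}

\newtheorem{lm}{Lemma}[section]
\newtheorem{teo}[lm]{Theorem}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem{coro}[lm]{Corollary}
\newtheorem{prop}[lm]{Proposition}
\theoremstyle{definition}
\newtheorem{oss}[lm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\step}[1]{\vskip.2cm\noindent\underline{\it #1}}

\title{Sharp stability for the one-dimensional Lieb--Thirring inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sum of the moduli of the negative eigenvalues of $-d^2/dx^2-V$ is at most a multiple of $\int V^{3/2}$. The best constant, conjectured by Lieb and Thirring, was recently obtained by Read and Schulz. We determine the deficit in this inequality up to absolute constants. It is comparable to the squared distance of $V$ from a sum of solitons, plus an explicit interaction between neighbouring solitons. There is no restriction on the number of eigenvalues, nor on the number and the scales of the solitons.
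\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Aim of the paper}
Let $V$ belong to the class
\[
\cV=\{V\in L^{3/2}(\R)\,:\,V\ge 0\},
\]
and let $\lambda_1(V)<\lambda_2(V)<\dots$ be the negative eigenvalues of $H_V=-d^2/dx^2-V$. Their sum is the ground state energy of a system of free fermions in the well $-V$. The sharp bound on this energy is
\begin{equation}\label{LT}
\cD(V):=L\int_\R V^{3/2}\,dx-\sum_j|\lambda_j(V)|\ge 0,\qquad L=\frac{4}{3\sqrt3\,\pi}.
\end{equation}
With $|\lambda_1(V)|$ in place of the sum, this is due to Keller \cite{Ke}. The full inequality was conjectured by Lieb and Thirring \cite{LT} in 1976 and proved by Read and Schulz \cite{RS} in 2026. Equality holds for the {\it solitons}
\begin{equation}\label{soliton}
W_{k,y}=\frac{3\pi^2}{4}\,\rho_{k,y}^2,\qquad\mbox{where}\quad \rho_{k,y}(x)=\frac{k}{\pi\cosh(k(x-y))},\quad k>0,\ y\in\R.
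\end{equation}
Each of them has the single negative eigenvalue $-k^2/4$, with normalized eigenfunction $\sqrt{\rho_{k,y}}$.

Our subject is the stability of \eqref{LT}: what does the {\it deficit} $\cD(V)$ say about $V$? Two results on optimal potentials serve as models. Brasco and Buttazzo \cite{BB} showed that, under an $L^p$ constraint on the potential, the gap from the optimal Dirichlet energy controls a power of the distance from the optimal potential. Carlen, Frank and Lieb \cite{CFL} proved that the deficit in Keller's inequality controls the squared distance from the optimal potentials. Both results concern a single state function.

For the whole spectrum, an estimate of this form is false. A sum of solitons placed far from each other has a small deficit, although it is far from each single soliton. The number of solitons in such a sum is arbitrary, and so are the ratios of their widths. A stability estimate for \eqref{LT} has to detect all these configurations, and its constant should not depend on their complexity.

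\subsection{Main results}
A {\it chain} is a finite, possibly empty, family $\cC=\{(k_j,y_j)\}_{j=1}^M$ with $k_j>0$ and $y_1<\dots<y_M$, such that
\[
k_j^-R_j\ge 10,\qquad\mbox{where}\quad R_j=y_{j+1}-y_j,\quad k_j^-=\min\{k_j,k_{j+1}\},\quad k_j^+=\max\{k_j,k_{j+1}\}.
\]
Its potential and its {\it interaction} are
\begin{equation}\label{interaction}
W_\cC=\sum_{j=1}^M W_{k_j,y_j},\qquad \cI(\cC)=\sum_{j=1}^{M-1}I_j,\qquad I_j=(k_j^-)^2\,e^{-k_j^-R_j}\,\min\left\{k_j^-R_j,\ \frac{k_j^+}{k_j^+-k_j^-}\right\},
\end{equation}
with the convention $1/0=+\infty$. For $V\in\cV$ we set
\[
\cR(V)=\inf_{\cC}\left\{\int_\R\Big(V^{3/4}-W_\cC^{3/4}\Big)^2dx+\cI(\cC)\right\}.
\]

\begin{theoA}[Stability of the potentials]
There exist two absolute constants $c,C>0$ such that for every $V\in\cV$
\[
c\,\cR(V)\le L\int_\R V^{3/2}\,dx-\sum_j|\lambda_j(V)|\le C\,\cR(V).
\]
In particular, if $\|V\|_{L^{3/2}(\R)}=1$, then
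\[
\sum_j|\lambda_j(V)|\le L-c\,\inf_\cC\Big\{\|V-W_\cC\|^2_{L^{3/2}(\R)}+\cI(\cC)\Big\}.
\]
\end{theoA}

Since the first estimate is two-sided, the remainder $\cR$ is the best possible up to a constant factor. The lower bound comes from an improvement of the kinetic form of \eqref{LT}.

\begin{theoB}[Stability of the densities]
There exists an absolute constant $c>0$ such that, for every $N$ and every $u_1,\dots,u_N\in H^1(\R)$ orthonormal in $L^2(\R)$, the density $\rho=\sum_j|u_j|^2$ satisfies
\[
\sum_{j=1}^N\int_\R|u_j'|^2\,dx\ge\frac{\pi^2}{4}\int_\R\rho^3\,dx+c\,\cR\left(\frac{3\pi^2}{4}\,\rho^2\right).
\]
\end{theoB}

The proofs use no compactness, so the constants are computable.

The closest earlier results are \cite{CFL}, which treats the first eigenvalue by the method of Bianchi and Egnell \cite{BE}, and \cite{RS}, which gives Theorem B without the remainder. We know of no previous stability estimate for \eqref{LT}. The importance of the exponentially small interaction of two distant solitons in the Lieb--Thirring problem was shown by Frank, Gontier and Lewin \cite{FGL}. Quantitative estimates near sums of several bubbles are known for almost critical points of the Sobolev inequality \cite{FG,DSW}, with constants depending on the number of bubbles. The sharp constant is also known for the other moments $\sum_j|\lambda_j|^\gamma$ in one dimension, see \cite{HLT} for $\gamma=1/2$ and \cite{OAI} for $1/2<\gamma<3/2$. Our results cover only the case $\gamma=1$.

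We start from an identity of Read and Schulz, which extends an argument of Benguria and Loss \cite{BL} and involves an $N\times N$ matrix. We show that two scalar quantities built from this matrix solve the differential equations of a soliton, up to errors controlled by the deficit and independent of $N$. This locates the solitons. To find their interaction, we prove that between two neighbours the problem reduces to the case $N=2$.

\subsection{Plan of the paper}
Section \ref{sec:prel} contains the notation and two auxiliary lemmas. In Section \ref{sec:sharp} we recall the Read--Schulz identity and derive the scalar differential inequalities. Theorem B is proved in Section \ref{sec:dens} (Theorem \ref{teo:dens}). The last section contains the proof of Theorem A (Theorem \ref{teo:pot} and Corollary \ref{coro}) and an estimate for the eigenfunctions.

\section{Preliminaries}\label{sec:prel}

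The letters $c,C$ denote positive absolute constants, which may change from line to line. We write $f\simeq g$ if $c\,g\le f\le C\,g$. For a chain we abbreviate $W_j=W_{k_j,y_j}$ and $\rho_j=\rho_{k_j,y_j}$. On $\cV$ we use the distance
\[
d(V,W)=\big\|V^{3/4}-W^{3/4}\big\|_{L^2(\R)}.
\]
By the triangle inequality, $\sqrt{\cR}$ is $1$-Lipschitz with respect to $d$.

Let $\cU$ be the set of all $U\in H^1(\R;\R^N)$, with $N$ arbitrary, such that $\int_\R U\otimes U\,dx\le 1$ in the sense of matrices. Equivalently, the operator $\sum_j|u_j\rangle\langle u_j|$ is at most $1$. The real and imaginary parts of a complex orthonormal family form an element of $\cU$ with the same density and kinetic energy. We set
\[
\rho=\rho_U=|U|^2,\qquad V_U=\frac{3\pi^2}{4}\,\rho_U^2,\qquad \delta(U)=\int_\R\left(|U'|^2-\frac{\pi^2}{4}\,\rho_U^3\right)dx.
\]

\begin{lm}\label{lm:dual}
For every $V\in\cV$ we have
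\[
\cD(V)=\inf_{U\in\cU}\big\{\delta(U)+Y(V,U)\big\},\qquad Y(V,U):=\int_\R\left(L\,V^{3/2}-V\rho_U+\frac{\pi^2}{4}\,\rho_U^3\right)dx\simeq d(V,V_U)^2.
\]
\end{lm}
\begin{proof}
The first formula is the variational principle $\sum_j\lambda_j(V)=\inf_{\cU}\int(|U'|^2-V\rho_U)$. If we write $V=3\pi^2f^2/4$ with $f\ge0$, the integrand of $Y$ becomes
\[
\frac{\pi^2}{4}\,(f-\rho)^2\,(2f+\rho)\simeq\big(f^{3/2}-\rho^{3/2}\big)^2.\qedhere
\]
\end{proof}

The next lemma allows us to discard the tails of all the solitons at once.

\begin{lm}\label{lm:tails}
Let $\cC$ be a chain and let $J_j\supset(y_j-1/k_j,\,y_j+1/k_j)$ be pairwise disjoint open intervals. Then
\[
d\Big(W_\cC,\sum_jW_j\,1_{J_j}\Big)^2\le C\sum_j\int_{\R\setminus J_j}\rho_j^3\,dx.
\]
\end{lm}
\begin{proof}
The left-hand side is at most $\int(\sum_jW_j1_{\R\setminus J_j})^{3/2}$. By symmetry it is enough to estimate $T=\sum_jW_j1_{(b_j,\infty)}$, where $b_j$ is the right endpoint of $J_j$ and the terms with $b_j=\infty$ are omitted. For $x>b_j$ we have $W_j(x)\le4\,W_j(b_j)\,e^{-2k_j(x-b_j)}$. Set $G_j=(b_j-1/k_j,b_j)\subset J_j$, and let $\mathcal{M}$ be the Hardy--Littlewood maximal operator. For every $g\ge0$,
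\[
\int_\R T\,g\,dx\le C\sum_j\frac{W_j(b_j)}{k_j}\,\inf_{G_j}\mathcal{M}g\le C\int_\R\Big(\sum_jW_j(b_j)\,1_{G_j}\Big)\,\mathcal{M}g\,dx.
\]
The sets $G_j$ are disjoint and $\mathcal{M}$ is bounded on $L^3$. By duality,
\[
\int_\R T^{3/2}\,dx\le C\sum_j\frac{W_j(b_j)^{3/2}}{k_j}\le C\sum_j\int_{b_j}^\infty\rho_j^3\,dx.\qedhere
\]
\end{proof}

\section{The sharp inequality}\label{sec:sharp}

Let $U\in H^1(\R;\R^N)$, and let $A$ be a symmetric matrix function such that
\begin{equation}\label{path}
A'=U\otimes U,\qquad \varepsilon\le A\le1-\varepsilon,
\end{equation}
for some $\varepsilon>0$. No constant will depend on $\varepsilon$ or $N$. At each point $x$ choose an orthonormal eigenbasis $e_i$ of $A(x)$, with eigenvalues $\alpha_i$. Set $q(s)=\pi\cot(\pi s)$ and
\[
v_i=U\cdot e_i,\qquad w_i=U'\cdot e_i,\qquad p_i=v_i^2,\qquad s_{ij}=\frac{\alpha_i+\alpha_j}{2},\qquad \sigma_{ij}=\sin(\pi s_{ij}),
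\]
\[
B_i=\sum_jp_j\,q(s_{ij}),\qquad r_i=w_i-\frac12\,v_iB_i,\qquad F=\frac14\sum_{i,j}p_ip_j\,q(s_{ij}).
\]
With $z_{il}=\pi(\alpha_i-\alpha_l)/2$, we also define
\[
S=\frac{\pi^2}{4}\sum_{i,j,l}\frac{p_ip_jp_l}{\sigma_{ij}\,\sigma_{lj}}\left(\frac{\sin z_{il}}{z_{il}}-\cos z_{il}\right),\qquad \omega=|r|^2+S.
\]
The functions $F$, $|r|$ and $S$ do not depend on the choice of the basis. The following identity is taken from \cite[Section 1]{RS}. As we need it pointwise, we include a short proof.

\begin{prop}[Read--Schulz]\label{prop:RS}
The function $F$ is locally absolutely continuous and
\begin{equation}\label{identity}
|U'|^2-\frac{\pi^2}{4}\,\rho^3-F'=\omega\qquad\mbox{a.e. in }\R.
\end{equation}
In particular, $\int_\R\omega\,dx=\delta(U)$.
\end{prop}
\begin{proof}
Denote by $q[s,t]$ the divided difference of $q$. We claim that
\[
F'=\sum_iv_iw_iB_i+\frac14\sum_{i,j,l}p_ip_jp_l\,q[s_{ij},s_{lj}].
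\]
If $q(s)$ is replaced by $e^{2\zeta s}$ with $\zeta$ imaginary, then $F=(U\cdot e^{\zeta A}U)^2/4$, and the claim follows from $A'=U\otimes U$ and Duhamel's formula. The claim is linear in $q$, and $q$ is smooth near $[\varepsilon,1-\varepsilon]$, so the general case follows by Fourier inversion. Completing the square, we get
\[
|U'|^2-F'=|r|^2-\frac14\sum_{i,j,l}p_ip_jp_l\,\Big(q(s_{ij})\,q(s_{lj})+q[s_{ij},s_{lj}]\Big).
\]
Now \eqref{identity} follows from
\[
q(s)\,q(t)+q[s,t]=-\pi^2-\frac{\pi^2}{\sin(\pi s)\sin(\pi t)}\left(\frac{\sin z}{z}-\cos z\right),\qquad z=\pi(s-t).
\]
Finally, $|F|\le\rho^2\max_{[\varepsilon,1-\varepsilon]}|q|$ vanishes at infinity.
\end{proof}

Where $\rho>0$, let $\E$ denote the average over independent indices $i,j,l$, each with law $p_i/\rho$. We set
\[
a=\E[\alpha_i]=\frac{U\cdot AU}{\rho},\qquad \Sigma=\E\left[\frac{(\alpha_i-\alpha_l)^2}{\sigma_{ij}\,\sigma_{lj}}\right].
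\]
For $|z|\le\pi/2$ we have $z^{-1}\sin z-\cos z\ge z^2/3-z^4/30\ge z^2/4$. Hence
\begin{equation}\label{S}
S\ge\rho^3\,\Sigma.
\end{equation}
Moreover, Jensen's inequality and $0<\sigma_{ij}\le1$ give
\begin{equation}\label{var}
\E\big[(\alpha_i-a)^2\big]\le\Sigma,\qquad \E\left[\frac{(s_{ij}-a)^2}{\sigma_{ij}}\right]\le\E\left[\frac{(\alpha_i-a)^2}{\sigma_{ij}}\right]\le\Sigma.
\end{equation}
For a soliton one has $a'=\rho$ and $\rho'=\rho^2q(a)$. The next lemma shows that in general these equations hold up to errors depending only on $\rho$, $a$ and $\omega$.

\begin{lm}\label{lm:ode}
Almost everywhere on $\{\rho>0\}$ we have
\begin{equation}\label{ode}
|a'-\rho|\le C\,\frac{\omega}{\rho^2},\qquad \big|\rho'-\rho^2q(a)\big|\le2\sqrt{\rho\,\omega}+C\,\frac{\omega}{\rho\,\sin(\pi a)}.
\end{equation}
\end{lm}
\begin{proof}
We differentiate $a$ and use $w_i=r_i+v_iB_i/2$. After symmetrizing in $i$ and $l$, this gives
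\[
a'-\rho=\frac2\rho\sum_ir_iv_i\,(\alpha_i-a)+\frac\rho2\,\E\Big[\big(q(s_{ij})-q(s_{lj})\big)(\alpha_i-\alpha_l)\Big].
\]
By \eqref{var}, the first term is at most $2|r|\sqrt{\Sigma/\rho}$ in modulus. The second one is at most $C\rho\,\Sigma$, because $|q(s_{ij})-q(s_{lj})|=\pi|\sin z_{il}|/(\sigma_{ij}\sigma_{lj})$. The first inequality in \eqref{ode} now follows from \eqref{S}.

For the second one we have $\rho'=2\sum_iv_ir_i+\rho^2\,\E[q(s_{ij})]$, and
\[
\sin(\pi a)\,\E\big[q(s_{ij})-q(a)\big]=\pi\,\E\left[\frac{\sin(\pi(a-s_{ij}))}{\sigma_{ij}}\right].
\]
By \eqref{var}, the right-hand side differs from $\pi^2\,\E[(a-s_{ij})/\sigma_{ij}]$ by at most $C\Sigma$. By symmetry,
\[
\E\left[\frac{a-s_{ij}}{\sigma_{ij}}\right]=\E\left[\frac{\alpha_l-\alpha_i}{\sigma_{ij}}\right]=\frac12\,\E\left[\frac{(\alpha_l-\alpha_i)(\sigma_{lj}-\sigma_{ij})}{\sigma_{ij}\,\sigma_{lj}}\right],
\]
which is at most $\pi\Sigma/4$ in modulus. We conclude again by \eqref{S}.
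\end{proof}

\begin{oss}\label{oss:symm}
The reflection $(U(x),A(x))\mapsto(U(-x),1-A(-x))$ preserves \eqref{path}. It reflects $\rho$ and $\omega$, and it replaces $a(x)$ by $1-a(-x)$. The dilation $(U(x),A(x))\mapsto(\sqrt k\,U(kx),A(kx))$ also preserves \eqref{path}, and it replaces $\omega(x)$ by $k^3\omega(kx)$.
\end{oss}

\section{Stability for orthonormal systems}\label{sec:dens}

In this section $(U,A)$ satisfies \eqref{path}. We set $\mu(E)=\int_E\omega\,dx$, so that $\mu(\R)=\delta(U)$.

\subsection{Preliminary results}
On the open set $\{\rho>0\}$ we introduce a local scale $\kappa$ and a local position $\theta$ by
\[
\kappa=\frac{\pi\rho}{\sin(\pi a)},\qquad\theta=\log\tan\frac{\pi a}{2},\qquad\mbox{so that}\qquad\rho=\frac{\kappa}{\pi\cosh\theta}.
\]
We have $\theta'=\kappa\,a'/\rho$ and $\kappa'/\kappa=\rho'/\rho-q(a)\,a'$. Thus Lemma \ref{lm:ode} gives
\begin{equation}\label{ode2}
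|\theta'-\kappa|\le C\,\frac{\kappa\,\omega}{\rho^3},\qquad\left|\frac{\kappa'}{\kappa}\right|\le2\sqrt{\frac\omega\rho}+C\,\frac{\kappa\,\omega}{\rho^3}.
\end{equation}
A {\it center} is a point $y$ with $\rho(y)>0$ and $\theta(y)=0$. Let $\varepsilon_0\in(0,1)$ be a small constant. Given a center $y$, we set $k=\kappa(y)$ and
\[
t_\pm=\sup\left\{t\ge0\,:\,\left|\int_y^{y\pm t/k}\omega\,dx\right|\le\varepsilon_0\,k^2e^{-3t}\right\}>0,\qquad J(y)=\left(y-\frac{t_-}{k},\,y+\frac{t_+}{k}\right).
\]
The center is called {\it good} if $\min\{t_-,t_+\}\ge10$, and {\it bad} otherwise.

\begin{lm}\label{lm:track}
There is an absolute choice of $\varepsilon_0$ such that, for every center $y$, the interval $J=J(y)$ is bounded, $\rho>0$ on $\overline J$, and:
\begin{enumerate}
\item[i)] on $\overline J$ we have
\[
\left|\log\frac{\rho}{\rho_{k,y}}\right|\le\left|\log\frac\kappa k\right|+\big|\theta-k(x-y)\big|\le\frac1{20};
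\]
\item[ii)] if $x\in\overline J$ and $k|x-y|\le1$, the bound $1/20$ can be replaced by $C\sqrt{\mu(J)}/k$;
\item[iii)] we have
\[
\int_J\Big(\rho^{3/2}-\rho_{k,y}^{3/2}\Big)^2dx+\int_{\R\setminus J}\rho_{k,y}^3\,dx+\max_{\partial J}\frac{\rho^3}{\kappa}\le C\,\mu(J);
\]
\item[iv)] if $y$ is bad, then $\int_J\rho^3\,dx\le C\,\mu(J)$.
\end{enumerate}
\end{lm}
\begin{proof}
By Remark \ref{oss:symm} we may take $k=1$, $y=0$ and consider only $x\ge0$. Let $m=\mu((0,t_+))$, so that $m\,e^{3x}\le\varepsilon_0$ for $0\le x<t_+$. As long as $|\log\kappa|+|\theta-x|\le1$, we have $\rho\simeq e^{-x}$. Integrating the second inequality in \eqref{ode2}, with the help of the Cauchy--Schwarz inequality, and then the first one, we obtain
\begin{equation}\label{error}
|\log\kappa(x)|+|\theta(x)-x|\le C\Big(\sqrt m\,e^{x/2}+m\,e^{3x}\Big)\le 2\,C\sqrt{\varepsilon_0}.
\end{equation}
We fix $\varepsilon_0$ so that the last quantity is at most $1/20$. By continuity, $\rho>0$ and \eqref{error} hold up to $t_+$. Since $\theta$ is bounded by \eqref{path}, $t_+$ is finite, and therefore $m=\varepsilon_0\,e^{-3t_+}$. As $\log\cosh$ is $1$-Lipschitz, i) and ii) follow.

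By \eqref{error},
\[
\int_0^{t_+}\Big(\rho^{3/2}-\rho_{1,0}^{3/2}\Big)^2dx\le C\int_0^{t_+}e^{-3x}\big(m\,e^x+m^2e^{6x}\big)\,dx\le C\big(m+m^2e^{3t_+}\big)\le C\,m.
\]
The other two terms in iii) are bounded by $Ce^{-3t_+}\le Cm$. Finally, if $y$ is bad, then $\mu(J)\ge\varepsilon_0\,e^{-30}$, while $\int_J\rho^3\le C$ by i).
\end{proof}

\subsection{Location of the solitons}
By Lemma \ref{lm:track} i), the interval of a good center carries a mass $\int_J\rho\ge1/2$. Hence there is a maximal finite family of good centers $y_1<\dots<y_M$ whose intervals $J_j=J(y_j)$ are pairwise disjoint. With $k_j=\kappa(y_j)$, these centers form a chain $\cC$. We set $G=\bigcup_jJ_j$.

\begin{prop}\label{prop:outside}
We have $\displaystyle\int_{\R\setminus G}\rho^3\,dx\le C\,\delta(U)$.
\end{prop}
\begin{proof}
We divide the proof into three steps.

\step{Every good center lies in $G$.} Let $y$ be a good center and $k=\kappa(y)$. By maximality $J(y)$ meets some $J_j$, and we may suppose $y_j\le y$. The two intervals have a common point $z\in[y_j,y]$. Lemma \ref{lm:track} i), applied at $z$ for both centers, gives
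\[
k_j\le e^{1/10}\,k,\qquad k_j\,(z-y_j)-\frac1{20}\le\theta(z)\le-k\,(y-z)+\frac1{20}.
\]
Hence $k_j(y-y_j)\le1$, and $y\in J_j$.

\step{A monotonicity formula.} Let $(x_-,x_+)$ be a connected component of $\{\rho>0,\ \theta<0\}$. On it we have $q(a)\ge0$ and $2a\le\sin(\pi a)$, so that \eqref{ode} yields
\[
(\rho^2a)'\ge\rho^3-2\,\rho^{3/2}\sqrt\omega-C\,\omega\ge\frac12\,\rho^3-C\,\omega.
\]
Since $0\le\rho^2a\le C\rho^3/\kappa$, we get
\begin{equation}\label{mono}
\int_{x_-}^z\rho^3\,dx\le C\,\frac{\rho(z)^3}{\kappa(z)}+C\,\mu\big((x_-,z)\big),\qquad x_-<z<x_+.
\end{equation}

\step{Covering argument.} We claim that every $x\in\{\rho>0\}\setminus G$ belongs to an open interval $K$ such that
\begin{equation}\label{cover}
\int_{K\setminus G}\rho^3\,dx\le C\,\mu(K).
\end{equation}
If $\theta(x)=0$, then $x$ is a bad center by the first step. We take $K=J(x)$ and use Lemma \ref{lm:track} iv).

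Otherwise, by reflection, we may assume $\theta(x)<0$. Let $(x_-,x_+)$ be the component containing $x$. If $x_+=\infty$ or $\rho(x_+)=0$, then $\rho^3/\kappa\le\rho^2$ tends to $0$ at $x_+$, and \eqref{mono} gives \eqref{cover} with $K=(x_-,x_+)$. In the remaining case $x_+$ is a center. If it belongs to some $J_j$, we set $J=J_j$. If not, it is bad, and we set $J=J(x_+)$. We take $K=(x_-,x_+)\cup J$. The contribution of $J\setminus G$ is either zero or controlled by Lemma \ref{lm:track} iv). If the left endpoint $z$ of $J$ is larger than $x_-$, the contribution of $(x_-,z)$ is controlled by \eqref{mono} and Lemma \ref{lm:track} iii). This proves the claim.

Every compact subset of $\{\rho>0\}\setminus G$ is covered by finitely many of the intervals $K$, and these can be chosen so that no point lies in more than two of them. Summing \eqref{cover} gives the result.
\end{proof}

\subsection{Interaction of the solitons}
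We now show that two neighbouring solitons always produce a deficit.

\begin{prop}\label{prop:inter}
For $j=1,\dots,M-1$ we have $I_j\le C\,\nu_j$, where
\[
\nu_j=\mu\big(J_j\cup[y_j,y_{j+1}]\cup J_{j+1}\big)+\int_{[y_j,y_{j+1}]\setminus G}\rho^3\,dx.
\]
\end{prop}
\begin{proof}
We write $(k,y)$ and $(k',y')$ for the two solitons, and drop the index from $R_j$, $I_j$, $\nu_j$. By reflection we may assume $k\le k'$. Then
\[
I=k^2e^{-kR}\,\Lambda,\qquad 1\le\Lambda:=\min\left\{kR,\frac{k'}{k'-k}\right\}.
\]
Suppose that $\nu\le\eta\,I$. We will reach a contradiction if $\eta$ is a small absolute constant. The constants $c,C$ below do not depend on $\eta$. Note that
\begin{equation}\label{small}
\frac{\nu}{k^2}+\nu R^2\le C\,\eta.
\end{equation}

\step{Choice of the endpoints.} By the mean value theorem there are points $x_0,x_1$ such that
\[
\tfrac12\le k\,(x_0-y)\le1,\quad S(x_0)\le2k\nu,\qquad\qquad\tfrac12\le k'(y'-x_1)\le1,\quad S(x_1)\le2k'\nu.
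\]
Lemma \ref{lm:track} i) gives $\rho(x_0)\simeq k$, $\rho(x_1)\simeq k'$ and
\begin{equation}\label{ends}
\frac35\le a(x_0)\le\frac45,\qquad\frac15\le a(x_1)\le\frac25.
\end{equation}
By \eqref{S}, we also have
\begin{equation}\label{pure}
\rho^2\,\Sigma\le C\,\nu\qquad\mbox{at }x_0\mbox{ and at }x_1.
\end{equation}

\step{Reduction to two functions.} Since $A$ is nondecreasing, \eqref{ends} shows that $U(x_0)$ and $U(x_1)$ are not parallel. Let $X$ be the plane they span and $\Pi$ the orthogonal projection onto $X$. The pair $\widetilde U=\Pi U$, $\widetilde A=\Pi A|_X$ satisfies \eqref{path} in $X$. We mark with a tilde the associated quantities, and we claim that
\begin{equation}\label{reduced}
\int_{x_0}^{x_1}\widetilde\omega\,dx\le C\,\nu.
\end{equation}

The function $Z=U-\widetilde U$ vanishes at $x_0$ and $x_1$, and $\rho^3-\widetilde\rho^{\,3}\le3\rho^2|Z|^2$. Let $\bar x=(y+y')/2$. On $G\cap[y,y']$ we have $V_U\le e^{1/10}(W_{k,y}+W_{k',y'})$, by Lemma \ref{lm:track} i). Outside $G$ we use H\"older's inequality. Together with \eqref{small}, this gives
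\[
\int_{x_0}^{\bar x}(x-x_0)\,V_U\,dx\le e^{1/10}\left(\frac34\log2+\frac34\,k'R\,e^{-k'R}\right)+C\,(\nu R^2)^{2/3}\le1.
\]
In the same way, $\int_{\bar x}^{x_1}(x_1-x)\,V_U\,dx\le1$. On $(x_0,\bar x)$ we have $|Z(x)|^2\le(x-x_0)\int_{x_0}^{\bar x}|Z'|^2$, and similarly on $(\bar x,x_1)$. As in Bargmann's bound \cite{Ba}, it follows that $\int_{x_0}^{x_1}V_U|Z|^2\le\int_{x_0}^{x_1}|Z'|^2$. Therefore
\[
\int_{x_0}^{x_1}\left(|\widetilde U'|^2-\frac{\pi^2}{4}\,\widetilde\rho^{\,3}\right)dx\le\int_{x_0}^{x_1}\left(|U'|^2-\frac{\pi^2}{4}\,\rho^3\right)dx.
\]
In view of \eqref{identity}, the claim will follow once we show that $|F-\widetilde F|\le C\nu$ at $x_0$ and $x_1$.

At these two points $\widetilde U=U$ and $\widetilde a=a$. For $a\in[1/5,4/5]$ and $0<s<1$ we have
\[
\big|q(s)-q(a)-q'(a)(s-a)\big|\le C\,\psi(s),\qquad\psi(s):=\frac{(s-a)^2}{s(1-s)}=\frac{a^2}{s}+\frac{(1-a)^2}{1-s}-1.
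\]
Since $\E[s_{ij}]=a$, we obtain $|F-\rho^2q(a)/4|\le C\rho^2\,\E[\psi(s_{ij})]$, and likewise for $\widetilde F$. Set $\xi=U\otimes U/\rho$ and $\mathcal{A}=(A\otimes1+1\otimes A)/2$. Then
\[
\E\big[s_{ij}^{-1}\big]=\xi\cdot\mathcal{A}^{-1}\xi=\sup_{\zeta\in\R^N\otimes\R^N}\big(2\,\xi\cdot\zeta-\zeta\cdot\mathcal{A}\zeta\big).
\]
The same average for the reduced pair is obtained by restricting $\zeta$ to $X\otimes X$, so it is not larger. The argument applies to $\E[(1-s_{ij})^{-1}]$ as well, and hence to $\E[\psi(s_{ij})]$. Since $\sin(\pi s)\le4s(1-s)$, we have $\E[\psi(s_{ij})]\le4\Sigma$ by \eqref{var}. Thus $|F-\widetilde F|\le C\rho^2\Sigma\le C\nu$ by \eqref{pure}, and \eqref{reduced} is proved.

\step{Two scalar equations.} From now on $\alpha_i,e_i,v_i,p_i$, with $i=1,2$ and $\alpha_1\ge\alpha_2$, refer to the reduced pair. By \eqref{ends} and the monotonicity of $\widetilde A$,
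\[
\alpha_1\ge\frac35,\qquad\alpha_2\le\frac25\qquad\mbox{on }[x_0,x_1].
\]
Hence the eigenvalues and the eigenvectors can be taken of class $C^1$ there, with
\[
\alpha_i'=p_i,\qquad e_1'=\beta\,e_2,\qquad e_2'=-\beta\,e_1,\qquad\beta=\frac{v_1v_2}{\alpha_1-\alpha_2}.
\]
Moreover $q(s_{12})$ is bounded. Set $\kappa_i=\pi p_i/\sin(\pi\alpha_i)$ and $\theta_i=\log\tan(\pi\alpha_i/2)$. By \eqref{S},
\begin{equation}\label{S2}
\widetilde S\ge c\,p_1p_2\,(\kappa_1+\kappa_2)\ge c\,p_1p_2\,(p_1+p_2).
\end{equation}
From the definition of $\widetilde r$ we get
\[
v_i'=\frac12\,v_i^3\,q(\alpha_i)+g_i,\qquad\mbox{with}\quad g_i^2\le C\big(|\widetilde r|^2+p_1p_2\,(p_1+p_2)\big)\le C\,\widetilde\omega.
\]
Where $v_i\ne0$, this reads
\begin{equation}\label{ode3}
\theta_i'=\kappa_i,\qquad\frac{\kappa_i'}{\kappa_i}=\frac{2\,g_i}{v_i},\qquad\mbox{with}\quad\int_{x_0}^{x_1}g_i^2\,dx\le C\,\nu.
\end{equation}

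At $x_0$ we have $a-\alpha_2\ge1/5$. Thus, by \eqref{var} and \eqref{pure},
\[
\frac{p_2}{25}\le|(\widetilde A-a)U|^2\le|(A-a)U|^2\le\rho\,\Sigma\le C\,\frac{\nu}{k^2}\,\rho.
\]
It follows that $|p_1/\rho-1|+|\alpha_1-a|\le C\nu/k^2$ at $x_0$. Together with Lemma \ref{lm:track} ii) and \eqref{small}, this shows that
\[
E(x):=\left|\log\frac{\kappa_1(x)}{k}\right|+\big|\theta_1(x)-k(x-y)\big|
\]
satisfies $E(x_0)\le C\sqrt\nu/k$. As long as $E\le1$, we have $p_1\simeq k\,e^{-k(x-y)}$, and integrating \eqref{ode3} gives
\[
E(x)\le C\,\frac{\sqrt\nu}{k}\,e^{k(x-y)/2}.
\]
We argue in the same way for $v_2$, starting from $x_1$. By continuity, there is an absolute constant $c_0>0$ such that for $x\in[x_0,x_1]$
\begin{equation}\label{long}
\begin{aligned}
\nu\,e^{k(x-y)}\le c_0\,k^2\quad&\Longrightarrow\quad p_1(x)\simeq k\,e^{-k(x-y)},\\
\nu\,e^{k'(y'-x)}\le c_0\,k'^2\quad&\Longrightarrow\quad p_2(x)\simeq k'e^{-k'(y'-x)}\ \mbox{ and }\ \kappa_2(x)\simeq k'.
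\end{aligned}
\end{equation}

\step{Conclusion.} Consider the points $x=y'-t$ with
\[
1+\frac\Lambda4\le k't\le1+\frac\Lambda2.
\]
They belong to $[x_0,x_1]$, since $\Lambda\le kR$ and $kR\ge10$. At these points
\[
\frac{\nu\,e^{k'(y'-x)}}{k'^2}\le\eta\,\Lambda\,e^{1-\Lambda/2}\le C\eta,\qquad\frac{\nu\,e^{k(x-y)}}{k^2}\le\eta\,\Lambda\,e^{-kt}\le C\eta.
\]
For the last inequality, observe that either $\Lambda\le2$, or $k'<2k$ and then $kt\ge\Lambda/8$. Thus both conclusions in \eqref{long} hold if $\eta$ is small. Moreover $(k'-k)\,t\le3/2$, so \eqref{S2} gives
\[
\widetilde S\ge c\,k\,k'^2\,e^{-kR}
\]
on an interval of length $\Lambda/(4k')$. By \eqref{reduced} we get $\nu\ge c\,k\,k'e^{-kR}\Lambda\ge c\,I$. This contradicts $\nu\le\eta I$ if $\eta$ is small.
\end{proof}

\subsection{Stability of the densities}
The following statement contains Theorem B.

\begin{teo}\label{teo:dens}
For every $U\in\cU$ we have $\cR(V_U)\le C\,\delta(U)$.
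\end{teo}
\begin{proof}
Both sides are continuous when $U$ is replaced by $\sqrt{1-2\varepsilon}\,U$ and $\varepsilon\to0$. We may therefore assume $\int U\otimes U\le1-2\varepsilon$. Then $A(x)=\varepsilon+\int_{-\infty}^xU\otimes U$ satisfies \eqref{path}. Let $\cC$ be the chain constructed above. Lemma \ref{lm:track} iii) and Proposition \ref{prop:outside} give
\[
d\Big(V_U,\sum_jW_j1_{J_j}\Big)^2+\sum_j\int_{\R\setminus J_j}\rho_j^3\,dx\le C\,\delta(U).
\]
By Lemma \ref{lm:tails}, we obtain $d(V_U,W_\cC)^2\le C\,\delta(U)$. Each point belongs to at most two of the intervals $J_j\cup[y_j,y_{j+1}]\cup J_{j+1}$. Hence Propositions \ref{prop:inter} and \ref{prop:outside} give
\[
\cI(\cC)\le C\sum_j\nu_j\le C\,\delta(U).\qedhere
\]
\end{proof}

\section{Stability for potentials}\label{sec:pot}

\subsection{Preliminary results}
For the upper bound in Theorem A we need a trial family adapted to a given chain. We obtain it by prescribing the eigenvalues of the matrix $A$ and solving for its eigenvectors.

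\begin{lm}\label{lm:trial}
For every chain $\cC$ there exists $U\in\cU$ such that
\[
\delta(U)+d(V_U,W_\cC)^2\le C\,\cI(\cC).
\]
\end{lm}
\begin{proof}
For $M=0$ we take $U=0$, and for $M=1$ we take $U=\sqrt{\rho_1}$. Let $M\ge2$, set $y_0=-\infty$, $y_{M+1}=+\infty$, and let $d_j\ge10/k_j$ be the distance from $y_j$ to the nearest other center. The function $k\mapsto k^2e^{-kR}$ decreases for $kR\ge2$, so that
\begin{equation}\label{walls}
\sum_jk_j^2\,e^{-k_jd_j}\le2\,\cI(\cC).
\end{equation}

\step{Construction.} We set
\[
v_j=\sqrt{\rho_j}\,\min\big\{1,\ k_j(x-y_{j-1})_+,\ k_j(y_{j+1}-x)_+\big\},\qquad p_j=v_j^2,\qquad\alpha_j(x)=\int_{-\infty}^xp_j.
\]
On $[y_j,y_{j+1}]$ only $v_j$ and $v_{j+1}$ can be nonzero. Each half of $\rho_j$ has mass $1/2$, and its mass beyond distance $5/k_j$ on either side is at most $e^{-5}$. Considering separately the two halves of $[y_j,y_{j+1}]$, we see that $\alpha_j-\alpha_{j+1}\ge1/4$ on this interval.

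Let $e_1(x),\dots,e_M(x)$ be a continuous orthonormal frame of $\R^M$ which is constant for $x\le y_1$ and for $x\ge y_M$. On $[y_j,y_{j+1}]$ we require
\[
e_j'=\beta\,e_{j+1},\qquad e_{j+1}'=-\beta\,e_j,\qquad\beta=\frac{v_jv_{j+1}}{\alpha_j-\alpha_{j+1}},
\]
while the other vectors stay constant. We define $U=\sum_jv_je_j$. Then
\[
\Big(\sum_j\alpha_j\,e_j\otimes e_j\Big)'=U\otimes U.
\]
Since $\alpha_j(-\infty)=0$ and $\alpha_j(+\infty)\le1$, we have $U\in\cU$. Its density is $\rho_U=\sum_jp_j$.

\step{The cross terms.} We claim that
\[
X_j:=\int_{y_j}^{y_{j+1}}\Big(p_j\,|p_{j+1}'|+|p_j'|\,p_{j+1}+p_jp_{j+1}(p_j+p_{j+1})\Big)\,dx\le C\,I_j.
\]
By symmetry we may assume $k:=k_j\le k':=k_{j+1}$. With $R=R_j$ and $t=y_{j+1}-x$, we have
\[
p_j\le Ck\,e^{-k(R-t)}\min\{1,kt\}^2,\qquad|p_j'|\le Ck^2e^{-k(R-t)},\qquad p_{j+1}+\frac{|p_{j+1}'|}{k'}\le Ck'e^{-k't}.
\]
Therefore
\[
X_j\le C\,k\,k'e^{-kR}\int_0^R\big(k+k'\min\{1,kt\}\big)\,e^{-(k'-k)t}\,dt.
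\]
If $k'\le2k$, the integral is at most $3k\min\{R,1/(k'-k)\}$. If $k'>2k$, it is at most $\int_0^\infty k(1+k't)\,e^{-k't/2}\,dt=6k/k'$. The claim follows in both cases.

\step{Conclusion.} On $[y_j,y_{j+1}]$ we have
\[
|U'|^2=(v_j')^2+(v_{j+1}')^2+\frac{p_jp_{j+1}'-p_j'p_{j+1}}{\alpha_j-\alpha_{j+1}}+\frac{p_jp_{j+1}(p_j+p_{j+1})}{(\alpha_j-\alpha_{j+1})^2}.
\]
Since $\rho_U^3\ge\sum_jp_j^3$, it follows that $\delta(U)\le\sum_j\delta(v_j)+C\sum_jX_j$. Now $\delta(\sqrt{\rho_j})=0$, and $v_j=\sqrt{\rho_j}$ for $|x-y_j|\le d_j-1/k_j$. Thus $\delta(v_j)\le Ck_j^2e^{-k_jd_j}$, and \eqref{walls} gives $\delta(U)\le C\,\cI(\cC)$.

Finally, the intervals $K_j=(y_j-d_j/2,\,y_j+d_j/2)$ are disjoint, and $p_j=\rho_j$ on $K_j$. At each point at most two of the functions $p_i$ are nonzero, and
\[
\big((p+p')^{3/2}-p^{3/2}\big)^2\le C\,(p\,p'^2+p'^3)\qquad\mbox{for all numbers }p,p'\ge0.
\]
Hence
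\[
d\Big(V_U,\sum_jW_j1_{K_j}\Big)^2\le C\sum_jX_j+C\sum_j\int_{\R\setminus K_j}\rho_j^3\,dx.
\]
The last sum is at most $C\sum_jk_j^2e^{-3k_jd_j/2}\le C\,\cI(\cC)$. Lemma \ref{lm:tails} completes the proof.
\end{proof}

\subsection{Stability of the potentials}

\begin{teo}\label{teo:pot}
For every $V\in\cV$ we have $\cD(V)\simeq\cR(V)$.
\end{teo}
\begin{proof}
Let $U\in\cU$. By Theorem \ref{teo:dens} and Lemma \ref{lm:dual},
\[
\cR(V)\le2\,\cR(V_U)+2\,d(V,V_U)^2\le C\big(\delta(U)+Y(V,U)\big).
\]
Taking the infimum over $U$, we get $\cR(V)\le C\,\cD(V)$. Conversely, let $\cC$ be a chain and let $U$ be given by Lemma \ref{lm:trial}. Then
\[
\cD(V)\le\delta(U)+C\,d(V,V_U)^2\le C\big(d(V,W_\cC)^2+\cI(\cC)\big),
\]
and we take the infimum over $\cC$.
\end{proof}

\begin{coro}\label{coro}
If $V\in\cV$ and $\|V\|_{L^{3/2}(\R)}=1$, then
\[
\cD(V)\ge c\,\inf_\cC\Big\{\|V-W_\cC\|_{L^{3/2}(\R)}^2+\cI(\cC)\Big\}.
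\]
\end{coro}
\begin{proof}
The empty chain shows that $\cR(V)\le1$. In the definition of $\cR(V)$ it is thus enough to consider chains with $d(V,W_\cC)\le1$, and for these $\|W_\cC\|_{L^{3/2}}\le C$. From
\[
|V-W_\cC|\le C\,\big|V^{3/4}-W_\cC^{3/4}\big|\,(V+W_\cC)^{1/4}
\]
and H\"older's inequality, we get $\|V-W_\cC\|_{L^{3/2}}\le C\,d(V,W_\cC)$. Now we apply Theorem \ref{teo:pot}.
\end{proof}

\begin{oss}[Potentials of arbitrary sign]
Replacing a real potential $V$ by its positive part $V_+$ can only lower the eigenvalues. Thus
\[
\sum_j|\lambda_j(V)|\le L\int_\R V_+^{3/2}\,dx-c\,\cR(V_+)
\]
for every $V\in L^1_{\rm loc}(\R)$ with $V_+\in L^{3/2}(\R)$.
\end{oss}

\subsection{Stability of the state functions}
Individual eigenfunctions are not stable, since distant wells of the same depth resonate. The appropriate object is the orthogonal projection $P_V$ onto the negative spectral subspace of $H_V$.

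\begin{prop}
Let $V\in\cV$, let $\cC$ be a chain and $W=W_\cC$. Then, in the Hilbert--Schmidt norm,
\[
\Big\|(P_V-P_W)\,|H_W|^{1/2}\Big\|_{\rm HS}^2\le C\big(\cD(V)+d(V,W)^2\big).
\]
In particular, the left-hand side is at most $C\,\cD(V)$ for every chain which attains $\cR(V)$ up to a factor $2$.
\end{prop}
\begin{proof}
Let $U$ consist of the first $N$ normalized eigenfunctions of $H_V$, and let $P$ be the projection onto their span. We write $H_W=H_+-H_-$ for the decomposition into positive and negative parts, and use the standard identity (see for instance \cite{FLLS})
\[
\Big\|(P-P_W)\,|H_W|^{1/2}\Big\|_{\rm HS}^2=\big\|P\,H_+^{1/2}\big\|^2_{\rm HS}+\big\|(1-P)\,H_-^{1/2}\big\|_{\rm HS}^2={\rm Tr}\,(H_WP)+{\rm Tr}\,H_-.
\]
The right-hand side equals $\delta(U)+Y(W,U)-\cD(W)$. By \eqref{LT} and Lemma \ref{lm:dual}, it is at most
\[
C\big(\delta(U)+Y(V,U)+d(V,W)^2\big)=C\left(L\int_\R V^{3/2}\,dx-\sum_{j\le N}|\lambda_j(V)|+d(V,W)^2\right).
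\]
We let $N$ increase to the total number of negative eigenvalues, which may be infinite, and conclude by Fatou's lemma. The last assertion follows from Theorem \ref{teo:pot}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} V. Bargmann, On the number of bound states in a central field of force, Proc. Nat. Acad. Sci. USA {\bf 38} (1952), 961--966.

\bibitem{BL} R. D. Benguria, M. Loss, Connection between the Lieb--Thirring conjecture for Schr\"odinger operators and an isoperimetric problem for ovals on the plane, Contemp. Math. {\bf 362} (2004), 53--61.

\bibitem{BE} G. Bianchi, H. Egnell, A note on the Sobolev inequality, J. Funct. Anal. {\bf 100} (1991), 18--24.

\bibitem{BB} L. Brasco, G. Buttazzo, Improved energy bounds for Schr\"odinger operators, arXiv:1402.5865 (2014).

\bibitem{CFL} E. A. Carlen, R. L. Frank, E. H. Lieb, Stability estimates for the lowest eigenvalue of a Schr\"odinger operator, Geom. Funct. Anal. {\bf 24} (2014), 63--84.

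\bibitem{DSW} B. Deng, L. Sun, J. Wei, Sharp quantitative estimates of Struwe's decomposition, Duke Math. J. {\bf 174} (2025).

\bibitem{FG} A. Figalli, F. Glaudo, On the sharp stability of critical points of the Sobolev inequality, Arch. Ration. Mech. Anal. {\bf 237} (2020), 201--258.

\bibitem{FGL} R. L. Frank, D. Gontier, M. Lewin, The nonlinear Schr\"odinger equation for orthonormal functions II: application to Lieb--Thirring inequalities, Comm. Math. Phys. {\bf 384} (2021), 1783--1828.

\bibitem{FLLS} R. L. Frank, M. Lewin, E. H. Lieb, R. Seiringer, A positive density analogue of the Lieb--Thirring inequality, Duke Math. J. {\bf 162} (2013), 435--495.

\bibitem{HLT} D. Hundertmark, E. H. Lieb, L. E. Thomas, A sharp bound for an eigenvalue moment of the one-dimensional Schr\"odinger operator, Adv. Theor. Math. Phys. {\bf 2} (1998), 719--731.

\bibitem{Ke} J. B. Keller, Lower bounds and isoperimetric inequalities for eigenvalues of the Schr\"odinger equation, J. Math. Phys. {\bf 2} (1961), 262--266.

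\bibitem{LT} E. H. Lieb, W. E. Thirring, Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities, in {\it Studies in Mathematical Physics}, Princeton University Press, 1976, 269--303.

\bibitem{OAI} OpenAI, Sharp one-dimensional Lieb--Thirring constants, preprint (September 2026), available at github.com/openai/math.

\bibitem{RS} L. Read, M. R. Schulz, The sharp one-dimensional Lieb--Thirring inequality for the sum of eigenvalues, arXiv:2609.10478 (2026).

\end{thebibliography}

\end{document}
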